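\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\al}{\mathfrak a}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\maj}{maj}

\begin{document}
\title[Conjugacy of shifts of finite type on nonamenable groups]{Partial
dynamical systems, phase transitions and the conjugacy problem for
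shifts of finite type on nonamenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely generated nonamenable group, and in
particular the free group of rank two, carries a shift of finite type $Y$
such that no algorithm decides whether a given shift of finite type is
conjugate to $Y$. The proof attaches to a shift the partial action which
changes finitely many symbols at a time, and lets the halting of a Turing
machine govern a phase transition for its invariant measures.

It also follows that isomorphism of the AF algebras of these partial
actions is undecidable.
\end{abstract}

\maketitle

\section{Introduction}

The basic classification problem of symbolic dynamics is to decide whether
two shifts of finite type are conjugate. It can be posed over any finitely
generated group or monoid, and the answer depends on the geometry.

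Over $\N$ there is an algorithm, due to Williams \cite{Wi}, and Aubrun and
B\'eal \cite{AB} extended it to tree-shifts, that is, to free monoids. Over
$\Z$ the question is Williams' classification problem (see \cite{Bo}). There
Kim and Roush \cite{KR} showed that the weaker relation of shift equivalence
is decidable, and isomorphism of the stationary AF algebras of primitive
matrices is decidable by \cite{BJKR}.

Over $\Z^2$, on the other hand, Berger \cite{Be} showed that one cannot even
decide whether a shift of finite type is empty. Jeandel and Vanier \cite{JV}
deduced that conjugacy to a fixed shift is undecidable, and Carrasco-Vargas
\cite{CV} obtained results of this kind for other groups whose emptiness
problem is undecidable.

Neither approach reaches the free groups. The algorithms for monoids rely
on codes being one-sided, while emptiness is decidable over every virtually
free group (cf.\ \cite{MS} and \cite{BS}). As far as we know, the
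decidability of conjugacy has been open for every nonabelian free group. The
purpose of this paper is to settle it. We show in Theorem \ref{thm:main} that
\emph{conjugacy of shifts of finite type is undecidable over every finitely
generated nonamenable group, even when one of the two shifts is fixed}.

Our invariant can be stated in terms like those of Carlsen \cite{Ca}. He replaces a symbolic system by
a partial action together with a Boolean algebra of sets, forms a
$C^*$-algebra from these, and obtains quotients of it from invariant subsets.
We form a similar algebra from the partial action which alters
finitely many symbols. Over $\Z$ the resulting algebra goes back to Krieger
\cite{Kr}. Our invariant is whether each simple quotient has only one trace.
The relations among the maps $x\mapsto ax$, which generate Carlsen's partial
action for a full one-sided shift, also hold for maps which we define
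inside the group and use to construct conjugacies.

In outline, we fix one polynomial recursion on a forest in the group. Every
family of boxes which the recursion maps into itself defines a shift of finite
type, and shrinking the boxes by one step of the recursion does not change the
conjugacy class. An input for a Turing machine determines a family of large
boxes. If the machine halts, these can be shrunk in finitely many steps and
then joined to a fixed family. If it does not, they contain two solutions of
the recursion, and these give two traces on a simple quotient.

Several ingredients are borrowed. The forest comes from Whyte \cite{Wh}, and
the use of a paradoxical decomposition to give each site a private ray is
taken from Barbieri, Sablik and Salo \cite{BSS}. Our elementary move is a tree
version of Williams' exchange of $RS$ for $SR$, and chaining many small moves
is in the spirit of \cite{BKR}. Encoding Post's problem by affine contractions
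and probabilistic automata is a known device \cite{Du,BC}, as is the passage
from recursions on trees to Gibbs measures \cite[Chapter 12]{Ge}.

Section \ref{sec:not} fixes notation, and Section \ref{sec:pds} introduces the
partial action and the invariant. In Section \ref{sec:base} we construct a
rigid shift of forests. Sections \ref{sec:ker} and \ref{sec:box} associate
shifts to stochastic kernels and to families of boxes. Section \ref{sec:main}
contains the main theorem. Two appendices supply what we need about Post's
correspondence problem and Gibbs measures.

\section{Notation and preliminaries}\label{sec:not}

Throughout, $G$ is a finitely generated group, whose elements we also call
\emph{sites}, and $\N=\{1,2,\dots\}$. For a finite alphabet $\al$, the group
acts on $\al^G$ by $(gx)_v=x_{g^{-1}v}$. A \emph{shift of finite type}, or SFT,
is the set of points of $\al^G$ which avoid all translates of finitely many
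finite patterns. A \emph{conjugacy} is an equivariant homeomorphism. An SFT is
given to an algorithm by its alphabet and its forbidden patterns, with sites
written as words in the generators (cf.\ \cite{CV}).

We write $\UU=\{2^i3^j\mid i,j\in\Z\}$ for the group of positive units of
$\Z[1/6]$. It is dense in $(0,\infty)$. Hence, given $r\le t$ in $\UU$ and
$\rho<1$, there is a finite sequence in $\UU$ with
\begin{equation}\label{eq:steps}
t=t_0\ge t_1\ge\dots\ge t_k=r,\qquad t_{j+1}\ge\rho t_j .
\end{equation}

A polynomial is \emph{multi-affine} if it has degree at most one in each
variable. A polynomial map is \emph{read-once} if its coordinates are
multi-affine and no variable occurs in two different coordinates.

\section{The partial dynamical system of a shift of finite type}\label{sec:pds}

Let $X\subseteq\al^G$ be an SFT. Give $\al$ the structure of a cyclic group,
and let $\Gamma=\bigoplus_G\al$. For $\lambda\in\Gamma$ put
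\[
D_\lambda=X\cap(X+\lambda),\qquad
\theta_\lambda\colon D_{-\lambda}\to D_\lambda,\quad
\theta_\lambda(x)=x+\lambda .
\]
Then $(X,\theta,\Gamma)$ is a discrete partial dynamical system in the sense of
\cite[Section 3]{Ca}. Two points are in the same orbit exactly when they differ
at finitely many sites. The domains $D_\lambda$ are clopen, because adding
$\lambda$ can create a forbidden pattern in only finitely many places.

The domains need not separate points of $X$, so we enlarge the Boolean algebra
used in \cite[Section 5]{Ca} to the algebra of all clopen sets. Its dual is $X$
itself.

\begin{definition}
We let $\Aa(X)$ be the partial crossed product $C(X)\rtimes_\theta\Gamma$. We
say that $X$ has \emph{property \textup{(U)}} if every minimal nonempty closed
$\theta$-invariant subset of $X$ carries at most one $\theta$-invariant Borel
probability measure.
\end{definition}

The algebra $\Aa(X)$ is AF, since $\Gamma$ is locally finite and acts freely
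with clopen domains. Notice that a probability measure is $\theta$-invariant if
and only if, for every finite $K\subseteq G$, the conditional law of $x|_K$
given $x|_{G\setminus K}$ is uniform on the patterns which complete
$x|_{G\setminus K}$ to a point of $X$.

\begin{lemma}\label{lem:inv}
Let $f\colon X\to X'$ be a homeomorphism of SFTs which is equivariant for a
subgroup of finite index in $G$. Then $\Aa(X)\cong\Aa(X')$, and $X$ has property
\textup{(U)} if and only if $X'$ has.
\end{lemma}

\begin{proof}
By continuity at the sites of a finite transversal, and equivariance, there is a
finite $W\subseteq G$ such that $f(x)_v$ depends only on $x|_{vW}$ for every
$v$. So $f(x+\lambda)-f(x)$ is supported in a finite set depending only on
$\lambda$, and it is a locally constant function of $x\in D_{-\lambda}$. The
same holds for $f^{-1}$. Thus $f$ induces an isomorphism of the transformation
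groupoids of the two partial actions. Such an isomorphism preserves the
$C^*$-algebra, the closed invariant sets and the invariant measures.
\end{proof}

\begin{proposition}\label{prop:cstar}
An SFT $X$ has property \textup{(U)} if and only if no simple quotient of
$\Aa(X)$ has two different tracial states.
\end{proposition}

\begin{proof}
The partial action is free and $\Gamma$ is amenable. By
\cite[Theorem 3.5]{ELQ}, the ideals of $\Aa(X)$ therefore correspond to the open
invariant sets, and the simple quotients are the algebras $C(Z)\rtimes\Gamma$
with $Z$ minimal. By freeness, the tracial states of such an algebra correspond
bijectively to the invariant probability measures on $Z$
\cite[Proposition II.5.4]{Re}.
\end{proof}

\section{A construction of a rigid shift of forests}\label{sec:base}

From now on $G$ is nonamenable. We fix a finitely generated nonamenable subgroup
$G_0$. Until Example \ref{ex:free} the reader may take $G_0=G$.

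\begin{lemma}\label{lem:whyte}
There are a finite set $S\subseteq G_0$ and a map $p\colon G\to G$ without
periodic points such that $v^{-1}p(v)\in S$ for all $v$ and every site has
exactly nine preimages.
\end{lemma}

\begin{proof}
Whyte's theorem (\cite{Wh}, see also \cite{Se}) gives a free right action $*$ of
$\FF_2$ on the set $G_0$ such that $\{v^{-1}(v*f)\mid v\in G_0\}$ is finite for
each $f\in\FF_2$. Each orbit is a $4$-regular tree. Choose an end of each tree,
and let $p$ move every vertex two steps towards it. Then copy $p$ to the other
left cosets of $G_0$ by left translation.
\end{proof}

Fix such a set $S$ and a nonempty finite set $I$, and let
$\Lambda=S\times\{1,\dots,9\}\times I$. For $\beta\in\Lambda^G$ we write
$\beta_v=(d_v,j_v,i_v)$, and we call $p(v)=vd_v$ the \emph{parent} of $v$.

\begin{definition}
We let $B$ be the set of pairs $b=(\beta,\alpha)\in\Lambda^G\times\Lambda^G$
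which satisfy the following for every $v\in G$:
\begin{enumerate}
\item[(a)] for each $j\in\{1,\dots,9\}$ there is exactly one $v'$ with $p(v')=v$
and $j_{v'}=j$; we denote it by $c_jv$ and call it a \emph{child} of $v$;
\item[(b)] $\alpha_{c_1v}=\alpha_{c_2v}=\beta_v$ and
$\alpha_{c_3v}=\alpha_{c_4v}=\alpha_v$.
\end{enumerate}
We call $b$ \emph{acyclic} if $p$ has no periodic point. The \emph{word of $v$}
is
\[
w_v=i_{c_1v}\,i_{c_2c_1v}\,i_{c_2^2c_1v}\cdots\in I^{\N}.
\]
\end{definition}

The children of $v$ lie in $vS^{-1}$, so $B$ is an SFT. For each $b$ the maps
$c_1,\dots,c_9$ are injections whose ranges partition $G$, just like the maps
$x\mapsto ax$ on the full one-sided shift with nine symbols.

\begin{lemma}\label{lem:base}
The shift $B$ has the following properties.
\begin{enumerate}
\item For every $w\in I^{\N}$ there is an acyclic $b\in B$ with $w_v=w$ for all
$v$.
\item Two different points of $B$ differ at infinitely many sites.
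\item For every finite set $C$ and $n\ge1$ there is a conjugacy
$B\times(C^n)^G\to B\times(C^{n+8})^G$ which fixes the first coordinate.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $p$ from Lemma \ref{lem:whyte} and number the children of each site.
The map $(n,v)\mapsto c_2^nc_1v$, $n\ge0$, is injective, so the labels $i_v$ can
be chosen as required. Fix $a\in\Lambda$. Put $\alpha_v=\beta_{p(v)}$ if
$j_v\le2$, and $\alpha_v=a$ if $j_v\ge5$. If $j_v\in\{3,4\}$, copy $\alpha$ from
the nearest ancestor $v'$ with $j_{v'}\notin\{3,4\}$, or use $a$ if there is none.

(2) Suppose that $b$ and $b'=(\beta',\alpha')$ differ exactly on a finite set
$K$, and let $v\in K$. If the $j$th child of $v$ in $b$ is outside $K$, it has
the same label in $b'$, so it is also the $j$th child of $v$ in $b'$. By (b),
$\beta_v\ne\beta'_v$ therefore forces $c_1v,c_2v\in K$, and
$\alpha_v\ne\alpha'_v$ forces $c_3v,c_4v\in K$, children being taken in $b$.
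Different sites have different children. Hence $|K|\ge2|K|$, and $K$ is empty.

(3) Move the last of the $n$ coordinates from each site to its parent. Every site
loses one coordinate and receives nine, ordered by $j$.
\end{proof}

We call a family $(f_{b,v})_{b\in B,\,v\in G}$ \emph{local} if
$f_{b,v}=f(v^{-1}b)$ for a locally constant function $f$ on $B$. A local family
takes finitely many values, and $(f_{b,c_jv})$ is again local. We usually omit
$b$ from the notation. Conditions on local families are required to hold for all
$b$ and $v$, whether or not $b$ is acyclic.

\section{The shift of finite type associated to a kernel}\label{sec:ker}

Let $Q$ be a nonempty finite set. An \emph{$n$-ary kernel} is a local family of
transition probabilities $P_v(q\mid q_1,\dots,q_n)$ from $Q^n$ to $Q$ with values
in $\Z[1/6]$. For a $9$-ary kernel and $s\in Q^G$ we write
\[
P_v[s]=P_v(s_v\mid s_{c_1v},\dots,s_{c_9v}).
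\]

\begin{definition}
Let $M=6^8$. If $P$ is a $9$-ary kernel and $M^kP$ is integer valued, we put
\[
X_k(P)=\bigl\{(b,s,\omega)\in B\times Q^G\times\{0,\dots,M^k-1\}^G
\bigm| \omega_v<M^kP_v[s]\text{ for all }v\bigr\}.
\]
We call $k\ge1$ \emph{sufficient} for a kernel $P$ if $M^{k-1}P$ is integer valued.
\end{definition}

This is an SFT, and every large $k$ is sufficient.

\subsection{Conjugacies}

\begin{lemma}\label{lem:k}
The conjugacy class of $X_k(P)$ is the same for all sufficient $k$.
\end{lemma}

\begin{proof}
Let $k$ be sufficient and let $C$ have six elements. Dividing $\omega_v$ by $M$,
respectively $M^2$, with remainder gives
\[
X_k(P)\cong X_{k-1}(P)\times(C^8)^G,\qquad
X_{k+1}(P)\cong X_{k-1}(P)\times(C^{16})^G .
\]
These are conjugate by Lemma \ref{lem:base}(3).
\end{proof}

We write $X(P)$ for any one of these shifts.

\begin{lemma}\label{lem:sse}
Let $R$ be a $9$-ary kernel and $T$ a $1$-ary kernel, and put
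\begin{align*}
P_v(q\mid q_1,\dots,q_9)&=\sum_{r\in Q}T_v(q\mid r)\,R_v(r\mid q_1,\dots,q_9),\\
P'_v(q\mid q_1,\dots,q_9)&=\sum_{r_1,\dots,r_9\in Q}R_v(q\mid r_1,\dots,r_9)
\prod_{j=1}^9T_{c_jv}(r_j\mid q_j).
\end{align*}
Then $X(P)$ and $X(P')$ are conjugate.
\end{lemma}

\begin{proof}
Let $k$ be sufficient for $R$ and $T$. Let $Z$ be the SFT of all
$(b,s,s',\omega,\omega')$ with $b\in B$, $s,s'\in Q^G$ and integers
\[
0\le\omega_v<M^kT_v(s_v\mid s'_v),\qquad
0\le\omega'_v<M^kR_v(s'_v\mid s_{c_1v},\dots,s_{c_9v}).
\]

Fix $b$ and $s$. The constraints then split into a separate condition on each
triple $(s'_v,\omega_v,\omega'_v)$, and this condition has $M^{2k}P_v[s]$
solutions. Replace each triple by its rank among the solutions, in lexicographic
order. This is a local rule with a local inverse, so $Z\cong X_{2k}(P)$.

Now fix $b$ and $s'$ instead. Since the sets of children partition $G$, the
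constraints split into a separate condition on each tuple
\[
\bigl(\omega'_v,\ s_{c_1v},\omega_{c_1v},\ \dots,\ s_{c_9v},\omega_{c_9v}\bigr),
\]
and this condition has $M^{10k}P'_v[s']$ solutions. In the same way we get
$Z\cong X_{10k}(P')$. As $2k$ and $10k$ are sufficient for $P$ and $P'$,
Lemma \ref{lem:k} completes the proof.
\end{proof}

\subsection{Invariant sets and measures}

For $b\in B$ let $X_b$ be the fibre of $X(P)$ over $b$. Gibbs measures are
recalled in Appendix \ref{app:gibbs}.

\begin{proposition}\label{prop:fibres}
Suppose that all values of $P$ are positive. Then the minimal nonempty closed
$\theta$-invariant subsets of $X(P)$ are the fibres $X_b$. Taking the law of $s$
is a bijection from the $\theta$-invariant probability measures on $X_b$ to the
Gibbs measures on $Q^G$ for the weights $(P_v[\,\cdot\,])_{v\in G}$.
\end{proposition}

\begin{proof}
The fibre $X_b$ is closed, and it contains $(b,s,0)$ for every $s$. It is invariant
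by Lemma \ref{lem:base}(2). Let $(b,s,\omega)$ and $(b,s',\omega')$ be in $X_b$,
and let $K\subseteq G$ be finite. In the first point, replace $s$ by $s'$ on $K$
and its children, and $\omega$ by $\omega'$ on $K$. Put $\omega_v=0$ at the
finitely many other sites where $P_v[s]$ has changed. The result is in the orbit
of the first point and agrees with the second on $K$. So every fibre is minimal.
Since the fibres partition $X(P)$, there are no other minimal sets.

For finite $K$ put $K^+=K\cup p(K)$. The coordinates $s|_K$ enter $P_v[s]$ only
for $v\in K^+$. Under an invariant measure, the pair $(s|_K,\omega|_{K^+})$ is
uniformly distributed on its permitted values, given all other coordinates.
Counting the values of $\omega|_{K^+}$ shows that the conditional law of $s|_K$ is
proportional to $\prod_{v\in K^+}P_v[s]$. Hence the law of $s$ is a Gibbs measure.
Invariance also shows that, given $s$, the $\omega_v$ are independent and uniform
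in their ranges. So the law of $s$ determines the measure.

Conversely, draw $s$ from a Gibbs measure and then draw the $\omega_v$
independently and uniformly in their ranges. By the same count,
$(s|_K,\omega|_{K^+})$ is conditionally uniform given the other coordinates.
Conditioning further on $\omega|_{K^+\setminus K}$ shows that the measure is
invariant.
\end{proof}

\section{Shifts of finite type associated to families of boxes}\label{sec:box}

We now take $Q=\{-1,1\}^d$. For $m\in[-1,1]^d$ let
\[
\pi_m(q)=\prod_{l=1}^d\frac{1+q^lm^l}{2}
\]
be the product measure on $Q$ with mean $m$.

\begin{lemma}\label{lem:once}
If $H\colon([-1,1]^d)^n\to[-1,1]^d$ is read-once, then
\[
\sum_{q_1,\dots,q_n\in Q}\pi_{H(q_1,\dots,q_n)}(q)\prod_{j=1}^n\pi_{m_j}(q_j)
=\pi_{H(m_1,\dots,m_n)}(q)
\]
for all $q\in Q$ and $m_1,\dots,m_n\in[-1,1]^d$.
\end{lemma}

\begin{proof}
The function $\pi_{H(\,\cdot\,)}(q)$ is a product of multi-affine polynomials in
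disjoint sets of variables, so it is multi-affine. Its expectation under a product
measure is therefore its value at the mean.
\end{proof}

Fix a \emph{recursion}, by which we mean a local family of read-once maps
$F_v\colon(\R^d)^9\to\R^d$ with coefficients in $\Z[1/6]$.

\begin{definition}
A \emph{family of boxes} is a local family of sets $\Sigma_v\subseteq\R^d$, each a
product of intervals $[a-r,a+r]$ with $a\in\Z[1/6]$ and $r\in\UU$. For two such
families we write $\Sigma\searrow\Sigma'$ if
\[
F_v(\Sigma_{c_1v}\times\dots\times\Sigma_{c_9v})\subseteq\Sigma'_v\subseteq\Sigma_v .
\]
We call $\Sigma$ \emph{invariant} if $\Sigma\searrow\Sigma$. Let
$L_v\colon[-1,1]^d\to\Sigma_v$ be the affine bijection which is increasing in each
coordinate separately. For invariant $\Sigma$ we put
\begin{gather*}
F^\Sigma_v=L_v^{-1}\circ F_v\circ(L_{c_1v}\times\dots\times L_{c_9v}),\\
P^\Sigma_v(q\mid q_1,\dots,q_9)=\pi_{F_v^\Sigma(q_1,\dots,q_9)}(q),
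\qquad X(\Sigma)=X(P^\Sigma).
\end{gather*}
\end{definition}

The maps $F^\Sigma_v$ are read-once. Their coefficients are in $\Z[1/6]$ because the
radii are units, so $P^\Sigma$ is a kernel. We call $\Sigma$ \emph{strictly
invariant} if $F_v$ maps the product of the boxes of the children into the interior
of $\Sigma_v$. In that case all values of $P^\Sigma$ are positive.

\begin{proposition}\label{prop:shrink}
If $\Sigma\searrow\Sigma'$, then $\Sigma$ and $\Sigma'$ are invariant, and
$X(\Sigma)$ is conjugate to $X(\Sigma')$.
\end{proposition}

\begin{proof}
Invariance is immediate. Let $L'_v$ be the affine maps belonging to $\Sigma'$, and
define kernels by
\[
R_v(\,\cdot\mid q_1,\dots,q_9)=\pi_{(L'_v)^{-1}F_v(L_{c_1v}q_1,\dots,L_{c_9v}q_9)},
\qquad
T_v(\,\cdot\mid q)=\pi_{L_v^{-1}L'_vq}.
\]
The two inclusions in $\Sigma\searrow\Sigma'$ ensure that both means lie in
$[-1,1]^d$. By Lemma \ref{lem:once}, the kernels $P$ and $P'$ of Lemma
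\ref{lem:sse} are $P^\Sigma$ and $P^{\Sigma'}$.
\end{proof}

The next two propositions decide property (U) in the cases we need.

\begin{proposition}\label{prop:unique}
Suppose that $\Sigma$ is invariant and that every $F^\Sigma_v$ takes values in
$[-\sigma,\sigma]^d$, where $72d\sigma<1$. Then $X(\Sigma)$ has property \textup{(U)}.
\end{proposition}

\begin{proof}
Fix $b$. Every value of $P^\Sigma$ lies between $2^{-d}(1-\sigma)^d$ and
$2^{-d}(1+\sigma)^d$. The conditional law of $s_v$ given the other states is
proportional to a product of at most two weights, those of $v$ and $p(v)$. It is
therefore at least
\[
\Bigl(\frac{1-\sigma}{1+\sigma}\Bigr)^{2d}\ge1-4d\sigma
\]
times the uniform distribution. Any two such laws are at total variation distance at
most $4d\sigma$. The law depends on at most $18$ other sites, namely the children,
the parent and the siblings of $v$. So Theorem \ref{thm:dob} gives at most one Gibbs
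measure, and Proposition \ref{prop:fibres} applies.
\end{proof}

\begin{proposition}\label{prop:two}
Suppose that $\Sigma$ is strictly invariant and that, for some acyclic $b\in B$, the
system
\begin{equation}\label{eq:fix}
z_v=F_v(z_{c_1v},\dots,z_{c_9v}),\qquad z_v\in\Sigma_v\qquad(v\in G)
\end{equation}
has two different solutions. Then $X(\Sigma)$ does not have property \textup{(U)}.
\end{proposition}

\begin{proof}
Let $z$ be a solution and put $m_v=L_v^{-1}z_v$. By Proposition \ref{prop:fibres},
it is enough to construct a Gibbs measure under which each $s_v$ has law $\pi_{m_v}$.

As $b$ is acyclic, we can give each site an integer level so that $p$ raises the
level by one. Choose the states on level $-n$ independently with laws $\pi_{m_v}$,
and generate the higher levels one after another by $P^\Sigma$, with independent
randomness at each site. By Lemma \ref{lem:once} and \eqref{eq:fix}, the states on
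each higher level are again independent with laws $\pi_{m_v}$. The measures obtained
for different $n$ are therefore consistent, and they define a measure $\nu$ on $Q^G$.

Let $K$ be finite. Choose a finite $K'\supseteq K\cup p(K)$ which contains every site
having both an ancestor and a descendant in $K'$. Any finite set can be enlarged to
one with this property. Let $\partial$ be the set of children of $K'$ which are not in
$K'$. No site of $\partial$ is a proper ancestor of a site of $K'\cup\partial$. Hence
the states on $\partial$ are independent of each other and of the randomness used in
$K'$, and the marginal of $\nu$ on $K'\cup\partial$ is
\[
\prod_{v\in\partial}\pi_{m_v}(s_v)\prod_{v\in K'}P^\Sigma_v[s].
\]
Given the states on $(K'\cup\partial)\setminus K$, the law of $s|_K$ is thus
proportional to $\prod_{v\in K\cup p(K)}P_v^\Sigma[s]$. Letting $K'$ increase to $G$
shows that $\nu$ is a Gibbs measure.
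\end{proof}

\section{The conjugacy problem}\label{sec:main}

Appendix \ref{app:pcp} provides finite alphabets $I$ and $\Delta$ and two morphisms
$\phi,\psi\colon I^*\to\Delta^*$ which send letters to nonempty words. We extend them
to $I^{\N}$, and call $u\in\Delta^*$ \emph{extendable} if there is $w\in I^{\N}$ such
that $\phi(w)=\psi(w)$ and this sequence begins with $u$. By Proposition
\ref{prop:pcp}, the halting problem reduces to non-extendability. We use this $I$ in
the definition of $B$.

\subsection{The recursion}

Identify $\Delta$ with $\{1,\dots,|\Delta|\}$, and fix a power $N$ of $6$ with
$N\ge1000(|\Delta|+1)$. For a finite or infinite word $a=a_1a_2\cdots$ over $\Delta$ let
$\val(a)=\sum_ka_kN^{-k}$. Looking at the first difference, we see that
\begin{equation}\label{eq:sep}
|\val(a)-\val(a')|\ge\tfrac12N^{-\ell}
\end{equation}
whenever $a,a'\in\Delta^{\N}$ differ in one of their first $\ell$ letters. For a finite
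nonempty word $a$, the map $\tau_a(y)=\val(a)+N^{-|a|}y$ sends $[-1,1]$ into
$[-10^{-3},10^{-3}]$.

For $y=(y_1,\dots,y_9)\in(\R^4)^9$, where $y_j=(y_j^1,\dots,y_j^4)$, define
\begin{align*}
H_v(y)&=\bigl(\tau_{\phi(i_v)}(y_2^1),\ \tau_{\psi(i_v)}(y_2^2),\
\tau_{\phi(i_v)}(y_2^3),\ y_1^3/N\bigr)\in\R^4,\\
E(y)&=\bigl(y_1^1-y_1^2,\ y_1^1/N-y_1^4,\ \dots,\ y_1^1/N-y_9^4\bigr)\in\R^{10}.
\end{align*}
Here the superscripts denote coordinates. Put
\[
J^0_v=[-1,1]^4,\qquad J_v^{n+1}=H_v(J^n_{c_1v}\times\dots\times J^n_{c_9v}).
\]
The coordinates of $H_v$ are affine functions of four different variables, and their
slopes are negative powers of $N$. By induction, $J^n$ is a family of boxes with sides
of length at most $2N^{-n}$, and $J_v^{n+1}$ lies in the interior of $J_v^n$. Let
$\eta_v$ be the only point of $\bigcap_nJ^n_v$. Then
$\eta_v=H_v(\eta_{c_1v},\dots,\eta_{c_9v})$, and iterating this identity gives
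\[
\eta^1_{c_1v}=\eta^3_{c_1v}=N\eta_v^4=\val\phi(w_v),\qquad
\eta^2_{c_1v}=\val\psi(w_v).
\]
Consequently the number $\gamma_v=1-\frac1{64}\|E(\eta_{c_1v},\dots,\eta_{c_9v})\|^2$
satisfies
\begin{equation}\label{eq:gamma}
\begin{split}
64(1-\gamma_v)={}&\bigl(\val\phi(w_v)-\val\psi(w_v)\bigr)^2\\
&+N^{-2}\sum_{j=1}^9\bigl(\val\phi(w_v)-\val\phi(w_{c_jv})\bigr)^2 .
\end{split}
\end{equation}
The first term tests whether the word of $v$ solves Post's problem. The second tests
whether $v$ agrees with its children.

Next let $\maj(x_1,x_2,x_3)=\frac12(x_1+x_2+x_3-x_1x_2x_3)$, and put
\begin{gather*}
\Phi(x_1,\dots,x_9)=2^{11}3^{-7}\maj(x_1,x_2,x_3)\maj(x_4,x_5,x_6)\maj(x_7,x_8,x_9),\\
h(t)=\Phi(t,\dots,t)=2^83^{-7}t^3(3-t^2)^3,\qquad t_*=\sqrt3/2 .
\end{gather*}

\begin{lemma}\label{lem:h}
Let $0<t\le1$. Then $|\Phi|\le h(t)\le4t^3$ on $[-t,t]^9$. Moreover $h(t)\le t$, with
equality exactly for $t=t_*$, and $h(t)/t$ is increasing on $(0,t_*]$.
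\end{lemma}

\begin{proof}
On $[-1,1]^3$ the function $\maj$ is odd and nondecreasing in each variable, which
gives the first bound. The second follows from $2^83^{-4}<4$. The function
$r(3-r)^3$ increases strictly on $[0,3/4]$, decreases strictly on $[3/4,1]$, and has
maximum $3^72^{-8}$. Taking $r=t^2$ gives the rest.
\end{proof}

We take $d=9$, write points of $\R^9$ as elements of $\R\times\R^4\times\R^4$, and define
\begin{equation}\label{eq:F}
F_v\bigl((x_j,y_j,y'_j)_{j=1}^9\bigr)=
\Bigl(\bigl(1-\tfrac1{64}\langle E(y),E(y')\rangle\bigr)\Phi(x),\ H_v(y),\ H_v(y')\Bigr).
\end{equation}
Denote the first coordinate by $F^0_v$. It is multi-affine because $y$ and $y'$ are
separate variables. The map $E$ uses only $y_1^1,y_1^2$ and the $y_j^4$, and $H_v$ uses
none of these. So $F$ is a recursion in the sense of Section \ref{sec:box}.

\begin{lemma}\label{lem:est}
Let $m\ge0$ and $0<t\le1$. If $|x_j|\le t$ and $y_j,y'_j\in J^m_{c_jv}$ for all $j$, then
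\[
|F_v^0|\le8t^3\qquad\text{and}\qquad|F^0_v|\le(\gamma_v+3N^{-m})\,h(t).
\]
\end{lemma}

\begin{proof}
Let $\gamma=1-\frac1{64}\langle E(y),E(y')\rangle$. The ten coordinates of $E(y)$ and of
$E(y')$ have absolute value at most $2$, so $0<\gamma<2$. Each is within $4N^{-m}$ of the
corresponding coordinate of $E(\eta_{c_1v},\dots,\eta_{c_9v})$, so
$|\gamma-\gamma_v|\le\frac{10\cdot16}{64}N^{-m}\le3N^{-m}$. Now use Lemma \ref{lem:h}.
\end{proof}

\subsection{Undecidability}

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated nonamenable group. Then there is a shift of finite type
$Y$ on $G$ such that no algorithm decides whether a given shift of finite type on $G$ is
conjugate to $Y$.

More precisely: there are a nonempty SFT $Y$ with property \textup{(U)}, and an algorithm
which produces from each $u\in\Delta^*$ a nonempty SFT $X_u$, such that
\begin{enumerate}
\item if $u$ is not extendable, then $X_u$ is conjugate to $Y$;
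\item if $u$ is extendable, then $X_u$ does not have property \textup{(U)}.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the recursion \eqref{eq:F}. Let $u$ have length $\ell$. Call a site $v$
\emph{marked} if $\phi(w_v)$ begins with $u$. This depends only on the first $\ell$
letters of $w_v$, so it is a local condition. For $m\ge0$ and $r\le t$ in $\UU$ define a
family of boxes by
\[
\Sigma(m,r,t)_v=
\begin{cases}
[-t,t]\times J^m_v\times J^m_v&\text{if $v$ is marked},\\
[-r,r]\times J^m_v\times J^m_v&\text{otherwise}.
\end{cases}
\]
For $r=t$ it does not depend on $u$. Put $\ep=2^{-7}$. By Lemma \ref{lem:est},
\begin{equation}\label{eq:small}
\Sigma(m,\ep,\ep)\searrow\Sigma(m+1,\ep,\ep)\qquad\text{for all }m\ge0 .
\end{equation}
We let
\[
Y=X\bigl(\Sigma(0,\ep,\ep)\bigr).
\]
Since $8\ep^2<10^{-3}$, Proposition \ref{prop:unique} applies with $d=9$ and
$\sigma=10^{-3}$. So $Y$ has property (U). It is nonempty, as its kernel is positive.

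Now put $\delta=2^{-9}N^{-2\ell-2}$. By \eqref{eq:sep} and \eqref{eq:gamma},
\begin{equation}\label{eq:border}
\gamma_v\le1-2\delta\quad\text{if $v$ is unmarked and has a marked child.}
\end{equation}
Choose $t_-,t_+\in\UU$ with
\[
\ep<t_-<t_*<t_+<1,\qquad(1-\delta)t_+<t_- .
\]
As $h(t_\pm)<t_\pm$, we can then choose $n$ with
\[
3N^{-n}\le\delta,\qquad(1+3N^{-n})h(t_-)<t_-,\qquad(1+3N^{-n})h(t_+)<t_+ .
\]
We divide the rest of the proof into four claims.

\begin{claim}\label{cl:inv}
Let $m\ge n$ and $t\in\UU\cap[t_-,t_+]$, and let the arguments of $F_v$ range over the
boxes of $\Sigma(m,t_-,t)$ at the children of $v$. Then $|F_v^0|<t_+$, and
$|F^0_v|<t_-$ if $v$ is unmarked.
\end{claim}

\begin{proof}
We apply Lemma \ref{lem:est}, noting that $\gamma_v\le1$. In all cases
$|F_v^0|\le(1+3N^{-n})h(t_+)<t_+$. Let $v$ be unmarked. If no child is marked, then
$|F^0_v|\le(1+3N^{-n})h(t_-)<t_-$. If some child is marked, then \eqref{eq:border} gives
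$|F_v^0|\le(1-\delta)h(t)\le(1-\delta)t_+<t_-$.
\end{proof}

In particular $\Sigma(n,t_-,t_+)$ is strictly invariant, and
\begin{equation}\label{eq:large}
\Sigma(m,t_-,t_+)\searrow\Sigma(m+1,t_-,t_+)\qquad\text{for all }m\ge n .
\end{equation}
We let
\[
X_u=X\bigl(\Sigma(n,t_-,t_+)\bigr).
\]
It is nonempty, again because its kernel is positive.

\begin{claim}
The shift $X_u$ can be computed from $u$.
\end{claim}

\begin{proof}
Since $t_*^2=3/4$, the conditions on $t_-,t_+$ and $n$ are inequalities between rational
numbers, so these parameters can be found by search. The kernel at $v$ is an explicit
rational function of the states, determined by the labels $i_{v'}$ at the descendants
$v'$ of $v$ down to depth $n+\ell+1$. We compute its table and a sufficient exponent.

To the fixed forbidden patterns of $B$ we add all labellings of this finite tree of
descendants which violate the inequality for $\omega_v$. In such a labelling, the labels
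$d_{v'}$ specify the position of each descendant as a word in $S^{-1}$. A labelling
which gives two different labels to the same site never occurs, so forbidding it is
harmless. Thus we need not solve the word problem of $G$.
\end{proof}

\begin{claim}
If $u$ is not extendable, then $X_u$ is conjugate to $Y$.
\end{claim}

\begin{proof}
The set of $w\in I^{\N}$ for which $\phi(w)$ begins with $u$ is compact. The continuous
function $\val\phi(w)-\val\psi(w)$ has no zero on it, by \eqref{eq:sep} and the
assumption. So by \eqref{eq:gamma} there is $\delta'\in(0,1/2)$ such that
$\gamma_v\le1-2\delta'$ for every $b$ and every marked $v$. Fix $m\ge n$ with
$3N^{-m}\le\delta'$.

Let $t_-\le t'\le t\le t_+$ be in $\UU$, with $t'\ge(1-\delta')t$. On the boxes of
$\Sigma(m,t_-,t)$, Lemma \ref{lem:est} gives $|F_v^0|\le(1-\delta')t\le t'$ at marked
sites, and Claim \ref{cl:inv} gives $|F^0_v|<t_-$ at the others. Hence
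\begin{equation}\label{eq:cross}
\Sigma(m,t_-,t)\searrow\Sigma(m,t_-,t').
\end{equation}
Next put $\rho=(1+3N^{-n})h(t_-)/t_-$, so that $\rho<1$. Since $h(t)/t$ is increasing on
$(0,t_-]$, Lemma \ref{lem:est} gives
\begin{equation}\label{eq:down}
\Sigma(m,t,t)\searrow\Sigma(m,t',t')
\end{equation}
for $t,t'\in\UU$ with $\rho t\le t'\le t\le t_-$.

Consider the five families
\[
\Sigma(n,t_-,t_+),\quad\Sigma(m,t_-,t_+),\quad\Sigma(m,t_-,t_-),\quad
\Sigma(m,\ep,\ep),\quad\Sigma(0,\ep,\ep).
\]
Consecutive ones are joined by finitely many steps of the form \eqref{eq:large},
\eqref{eq:cross}, \eqref{eq:down} and \eqref{eq:small}, respectively. For the second and
third links we use \eqref{eq:steps}, and the last link is traversed backwards. By
Proposition \ref{prop:shrink}, all five define conjugate shifts.
\end{proof}

\begin{claim}
If $u$ is extendable, then $X_u$ does not have property \textup{(U)}.
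\end{claim}

\begin{proof}
Let $\phi(w)=\psi(w)$ begin with $u$. By Lemma \ref{lem:base}(1) there is an acyclic $b$
with $w_v=w$ for all $v$. For this $b$ every site is marked, and $\gamma_v=1$ by
\eqref{eq:gamma}. Since $h(0)=0$, $h(t_*)=t_*$ and $t_*<t_+$, both
\[
z_v=(0,\eta_v,\eta_v)\qquad\text{and}\qquad z_v=(t_*,\eta_v,\eta_v)
\]
solve \eqref{eq:fix} for $\Sigma(n,t_-,t_+)$. Proposition \ref{prop:two} applies.
\end{proof}

By Lemma \ref{lem:inv}, $X_u$ is therefore conjugate to $Y$ if and only if $u$ is not
extendable. This is undecidable by Proposition \ref{prop:pcp}.
\end{proof}

\begin{corollary}
Let $G$ and $Y$ be as in Theorem \ref{thm:main}. Each of the following properties of a
nonempty SFT $X$ on $G$ is undecidable:
\begin{enumerate}
\item the actions on $X$ and $Y$ of some subgroup of finite index are conjugate;
\item the AF algebras $\Aa(X)$ and $\Aa(Y)$ are isomorphic.
\end{enumerate}
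\end{corollary}

\begin{proof}
By Lemma \ref{lem:inv} and Proposition \ref{prop:cstar}, each property follows from
conjugacy to $Y$ and implies property (U). So it holds for $X_u$ exactly when $u$ is not
extendable.
\end{proof}

\begin{example}\label{ex:free}
Let $G=\FF_k$ with $k\ge2$, and take for $G_0$ a free subgroup of rank two and infinite
index. All our rules relate only sites in the same left coset of $G_0$, so the
restrictions of a point to different cosets can be chosen independently. A group is not
a finite union of cosets of subgroups of infinite index. Hence for finite
$K,K'\subseteq G$ there is $g$ with $gKG_0\cap K'G_0=\emptyset$. It follows that $Y$ and
all the $X_u$ are topologically transitive.

The conjugate pairs of SFTs on $\FF_k$ can be enumerated, as in \cite{JV}: one guesses two
local rules, and if they define mutually inverse maps, then by compactness this can be
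verified on the locally admissible patterns of some finite ball. Conjugacy to $Y$ is
therefore $\Sigma^0_1$-complete, and it stays undecidable for transitive inputs.
\end{example}

\begin{remark}
Since each site has nine children and one parent, $B$ has no $G$-invariant probability
measure. In particular our shifts have no finite orbits. The method does not settle the
conjugacy problem within the class of SFTs on $\FF_2$ with dense periodic points, and it
gives no information about amenable groups.
\end{remark}

\appendix

\section{Post's correspondence problem}\label{app:pcp}

Ruohonen \cite{Ru} showed that the existence of an infinite solution of Post's problem is
undecidable. We need a version with fixed morphisms and a prescribed prefix. It follows
from the usual simulation of Turing machines, which we include.

\begin{proposition}\label{prop:pcp}
There are finite alphabets $I,\Delta$ and morphisms $\phi,\psi\colon I^*\to\Delta^*$,
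sending letters to nonempty words, such that the halting problem many-one reduces to the
set of words in $\Delta^*$ which are not extendable.
\end{proposition}

\begin{proof}
Fix a universal deterministic Turing machine. Write its configurations as words
$\triangleright\,a\,q\,a'\,\triangleleft$, where $a,a'$ are tape words and $q$ is a state
letter. In the standard way, describe the machine by finitely many rewriting rules
$l\to r$. Each side of a rule contains exactly one state letter, and $\triangleleft$ can
occur only at its end. No rule applies to a halting configuration. Exactly one applies to
any other configuration, and it produces the successor.

Let $\Delta$ consist of these letters and a new letter $\#$. Let the pairs
$(\phi(i),\psi(i))$, $i\in I$, be the following:
\begin{enumerate}
\item $(\#\#,\#)$;
\item $(a,\#)$ for each letter $a\ne\#$;
\item $(a,a)$ for each letter $a\ne\#$ which is not a state;
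\item $(r,l)$ for each rule $l\to r$.
\end{enumerate}
For a configuration $\xi$ of length $n$ put $u=\#^{2n}\xi$. We show that $u$ is extendable
if and only if the machine runs forever from $\xi$.

If $\psi(w)$ begins with $u$, the first $2n$ letters of $w$ are of types (1) and (2). If
also $\phi(w)$ begins with $u$, they must be $n$ letters of type (1) followed by the $n$
letters of type (2) which spell $\xi$. This prefix has images $\#^{2n}\xi$ and $\#^{2n}$.
So $u$ is extendable if and only if
\begin{equation}\label{eq:queue}
\xi\,\phi(w')=\psi(w')\quad\text{for some }w'\in I^{\N}.
\end{equation}

Suppose that \eqref{eq:queue} holds. As $\triangleleft$ can occur in $\psi(i)$ only at the
end, we have $w'=w_1w''$ with $\psi(w_1)=\xi$. The word $w_1$ consists of letters of type
(3) and exactly one letter of type (4). Thus $\xi$ has the successor $\xi'=\phi(w_1)$, and
$\xi'\phi(w'')=\psi(w'')$. By induction the machine runs forever. Conversely, an infinite
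run $\xi=\xi_0,\xi_1,\dots$ gives words $w_k$ with $\psi(w_k)=\xi_{k-1}$ and
$\phi(w_k)=\xi_k$, and $w'=w_1w_2\cdots$ satisfies \eqref{eq:queue}.
\end{proof}

\section{Gibbs measures}\label{app:gibbs}

Our reference is \cite{Ge}. Let $Q$ be finite and let $(W_v)_{v\in G}$ be positive
functions on $Q^G$. Assume that each $W_v$ depends on finitely many coordinates and that
each coordinate enters finitely many $W_v$. A probability measure on $Q^G$ is a
\emph{Gibbs measure} for these weights if, for every finite $K\subseteq G$, the
conditional law of $s|_K$ given $s|_{G\setminus K}$ is proportional to the product of
those $W_v(s)$ which involve a coordinate in $K$.

For $v\ne v'$, let $C_{vv'}$ be the largest total variation distance between the
conditional laws prescribed for $s_v$ by two configurations which differ only at $v'$.
Distances are normalized to be at most $1$. We use Dobrushin's uniqueness theorem
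(\cite{Do}, \cite[Theorem 8.7]{Ge}) in the following form.

\begin{theorem}\label{thm:dob}
If $\sup_v\sum_{v'\ne v}C_{vv'}<1$, then there is at most one Gibbs measure.
\end{theorem}

\end{document}
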